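\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\pmat}{{\rm pm}}
\newcommand{\KL}{{\rm KL}}

\begin{document}

\title{Counting Latin squares and perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Latin square of order $n$ is an $n\times n$ array in which each of $n$ symbols occurs once in every row and once in every column. The classical upper and lower bounds on the number $L(n)$ of Latin squares come from inequalities for permanents, and differ by a factor $\exp\{\Theta(n\log^2 n)\}$.

We determine $L(n)$ up to a factor exponential in $n$, showing that
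$$
L(n)=(n/e^2)^{n^2}\,n^{3n/2}\,e^{O(n)}.
$$

We also show that Schrijver's lower bound on the number of perfect matchings of a $d$-regular bipartite graph on $2n$ vertices is correct to second order, as $d$ grows, whenever the graph has $o(nd^3/\log d)$ four-cycles. This condition is best possible. It follows that the dimer constant of ${\mathbb Z}^d$ is $\frac12\log (2d)-\frac12+\frac{1+o(1)}{8d}$, which confirms the first correction term in an expansion conjectured by Federbush.

Both results come from one upper bound on the entropy of a random perfect matching. The proofs adapt a scheme that Kahn, and Engbers and Galvin, developed for graph homomorphisms.
\end{abstract}

\section{Introduction and statement of results}\label{sec-intro}

A {\em perfect matching} of a graph $G$ is a set of edges covering each vertex exactly once, and $\pmat(G)$ denotes the number of perfect matchings. In this paper $G$ is a simple $d$-regular bipartite graph whose classes $\cE$ and $\cO$ each have size $n$. We regard a perfect matching as a bijection from $\cE$ to $\cO$. Logarithms are natural, $(a)_r$ is the falling factorial, and $C$ is an absolute constant whose value may change from one occurrence to the next.

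Two old counting problems can be phrased in these terms. A {\em Latin square} of order $n$ is a sequence $(\pi_1,\ldots,\pi_n)$ of perfect matchings, its {\em rows}, that partition the edges of $K_{n,n}$. We write $L(n)$ for the number of Latin squares. In statistical physics perfect matchings are called dimer coverings, and the {\em dimer problem} asks for their growth rate on the lattice ${\mathbb Z}^d$.

The basic tools for both problems are general bounds on $\pmat(G)$. Bregman's theorem \cite{Bregman} gives
\begin{equation}\label{bregman}
\log \pmat(G)\le \frac nd\log d!\le n\left(\log d-1+\frac{1+\log d}{d}\right),
\end{equation}
and the first inequality is tight for disjoint copies of $K_{d,d}$. In the other direction, Gurvits \cite{Gurvits} proved
\begin{equation}\label{gurvits}
\pmat(G)\ge d^n\,\frac{d!}{d^d}\left(1-\frac1d\right)^{(d-1)(n-d)}.
\end{equation}
This contains the van der Waerden bound $d^nn!/n^n$ of Egorychev and Falikman, and also Schrijver's bound $d^n(1-1/d)^{(d-1)n}$ \cite{Schrijver}. Since $(d-1)\log(1-1/d)\ge -1+1/(2d)$ and $d!\ge\sqrt{2\pi d}\,(d/e)^d$, it yields
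\begin{equation}\label{lower}
\log\pmat(G)\ge n\left(\log d-1+\frac1{2d}\right)+\frac12\log d.
\end{equation}

Once $n-d$ rows of a Latin square have been chosen, the next row is a perfect matching of a $d$-regular bipartite graph. Summing (\ref{bregman}) and (\ref{lower}) over $d$ therefore gives
\begin{equation}\label{classical}
\tfrac32 n\log n-O(n)\le \log L(n)-(n^2\log n-2n^2)\le \left(\tfrac14+o(1)\right)n\log^2n.
\end{equation}
(See \cite[Chapter 17]{vanLintWilson}, where the van der Waerden bound is used in place of (\ref{gurvits}).) To the best of our knowledge the upper bound in (\ref{classical}), which goes back to Bregman's theorem of 1973, has not been improved. The entropy argument of Linial and Luria \cite{LinialLuria}, which applies to permutations of any dimension, recovers its two leading terms.

More is known about rectangles. Godsil and McKay \cite{GodsilMcKay} found the asymptotic number of $k\times n$ Latin rectangles for $k=o(n^{6/7})$, and Leckey, Liebenau and Wormald have announced an extension to $k=o(n/\log^3n)$. Extrapolating the Godsil--McKay formula to $k=n-1$ suggests that the lower bound in (\ref{classical}) is the truth; see \cite{McKayWanless,Timashev} for conjectures of this kind. Our first main result proves this.

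\begin{thm}\label{thm-latin}
We have
$$
\log L(n)=n^2\log n-2n^2+\tfrac32\,n\log n+O(n).
$$
\end{thm}

We do not identify the linear term, so this stops short of an asymptotic formula for $L(n)$.

Our second result concerns a single graph. For fixed $d$, Ab\'ert, Csikv\'ari, Frenkel and Kun \cite{ACFK} showed that Schrijver's bound has the correct exponential rate when the girth tends to infinity. We let $d$ grow, and need much less than large girth. Write $c(e)$ for the number of four-cycles containing the edge $e$, and set
$$
\zeta=\zeta(G)=\frac1{nd^3}\sum_{e\in E(G)}c(e).
$$
Thus $G$ has $\zeta nd^3/4$ four-cycles, and $0\le\zeta<1$.

\begin{thm}\label{thm-graphs}
Along any sequence of graphs $G$ with $d\to\infty$ and $\zeta\log d\to0$,
$$
\log\pmat(G)=n\left(\log d-1+\frac{1+o(1)}{2d}\right).
$$
\end{thm}

The hypothesis cannot be weakened to $\zeta\log d\le a$ for any fixed $a>0$. Indeed, let a proportion $a/\log d$ of the vertices lie in components $K_{d,d}$, and let the rest of $G$ have no four-cycles. Then (\ref{lower}), applied to the rest of $G$, shows that the numerator $1+o(1)$ becomes at least $1+a+o(1)$.

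\medskip

The idea behind the proofs comes from the work of Engbers and Galvin \cite{EngbersGalvin} on homomorphisms from discrete tori, which extends that of Kahn \cite{Kahn}. In that setting a direct use of Shearer's lemma loses a term of order $1/d$ per vertex, a loss that is unavoidable for disjoint copies of $K_{d,d}$. They remove it with two devices. The coloring is exposed in an order that makes the local information responsible for the loss predictable from what has already been seen. Also, a crude comparison of upper and lower bounds on the entropy is used to control local statistics, and this control is fed back to sharpen the upper bound.

The corresponding loss here is the term of order $(\log d)/d$ in (\ref{bregman}), and we remove it with the same two devices. We expose a random perfect matching one edge at a time, and predict each edge from the degrees in the graph that remains. This works until the remaining graph is sparse. We then use the closeness of (\ref{bregman}) and (\ref{lower}) to show that this sparse graph behaves like a random one. For Latin squares the last step is an application of Shearer's lemma.

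The prediction step is our main technical result, and we need some notation to state it. Given a perfect matching $M$ of $G$, let $D(G,M)$ be the digraph on $\cE$ in which $u\to v$ if $u\ne v$ and $u$ is adjacent to $M(v)$. All its in-degrees and out-degrees are $d-1$. Conversely, for a digraph $D$ let $B(D)$ be the bipartite graph with two vertices $u,u'$ and an edge $uu'$ for each vertex $u$ of $D$, and with an edge $uv'$ for each arc $u\to v$. If $D=D(G,M)$ and $R\subseteq\cE$, then $B(D[R])$ is a copy of the subgraph of $G$ induced by $R\cup M(R)$. Finally, let $T(D)$ be the number of ordered triples $(u,w,v)$ of distinct vertices with $u\to w$, $w\to v$ and $u\to v$.

\begin{thm}\label{thm-technical}
Let $n\ge4$ and $2\le d\le n$. Let $(G,M)$ be any random pair in which $G$ is a $d$-regular bipartite graph on $\cE\cup\cO$ and $M$ is a perfect matching of $G$. Put $D=D(G,M)$, and suppose that $\omega\ge0$ satisfies
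\begin{equation}\label{omega}
\frac{\E\,T(D)}{n(d-1)}\le\frac{(d-2)^2}{n-2}+\omega.
\end{equation}
Let $j$ be an integer with $n/d\le j\le n$, put $K=dj/n$, and let $R$ be a uniform $j$-subset of $\cE$, independent of $(G,M)$. Then
\begin{multline*}
H(M\mid G)\le n\log d+\log\frac{n!}{n^n}+\Bigl[\E\log\pmat(B(D[R]))-j(\log K-1)\Bigr]\\
+\frac{Cn}{d\sqrt K}+\frac{2\omega n\log d}{d^2}.
\end{multline*}
\end{thm}

Several other ingredients have precedents. Exposing a matching in random order is Radhakrishnan's idea \cite{Radhakrishnan}. Non-uniform predictions for the next edge appear in the importance sampling of Beichl and Sullivan \cite{BeichlSullivan} and in the entropy argument of Anari and Rezaei \cite{AnariRezaei}. The permanent bounds are a standard way of comparing Latin squares with simpler models (see for example \cite{KwanSudakov}), and Kozma and Samotij \cite{KozmaSamotij} also derive approximate independence from bounds on relative entropy. Our first moment calculation is in the style of \cite{SchrijverValiant}, and our use of the roots of the matching polynomial follows \cite{ACFK}.

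\medskip

Section \ref{sec-dimer} applies Theorem \ref{thm-graphs} to the dimer problem. Theorems \ref{thm-latin} and \ref{thm-graphs} are deduced from Theorem \ref{thm-technical} in Section \ref{sec-deduce}. Theorem \ref{thm-technical} is proved in Section \ref{sec-tech}, which opens with the facts about entropy used throughout. Section \ref{sec-open} collects some open problems.

\section{The dimer problem in high dimensions}\label{sec-dimer}

The {\em dimer constant} $\lambda_d$ is the limit, as $m\to\infty$ through even values, of $m^{-d}$ times the logarithm of the number of perfect matchings of the box $\{1,\ldots,m\}^d$. Minc \cite{Minc} obtained an upper bound on $\lambda_d$ from Bregman's theorem, and Schrijver's inequality gives the lower bound $\frac12(\log(2d)+(2d-1)\log(1-\frac1{2d}))$ (see \cite{FriedlandPeled}). Together these say that
\begin{equation}\label{dimer-old}
\frac1{8d}\le\lambda_d-\left(\frac12\log(2d)-\frac12\right)\le\frac{\log(4\pi d)}{8d}+O(d^{-2}).
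\end{equation}
On the basis of a formal cluster expansion, Federbush \cite{Federbush} (see also \cite{FederbushFriedland}) conjectured that the middle quantity has an asymptotic expansion beginning $\frac1{8d}+\frac5{96d^2}$. We are not aware of an earlier proof that it is even $O(1/d)$.

\begin{cor}
As $d\to\infty$,
$$
\lambda_d=\frac12\log(2d)-\frac12+\frac{1+o(1)}{8d}.
$$
\end{cor}

\begin{proof}
For even $m\ge4$ the torus ${\mathbb Z}_m^d$ is $2d$-regular and bipartite, and each of its edges lies in at most $2d$ four-cycles, so $\zeta\le1/(2d)$. Theorem \ref{thm-graphs} applies for every choice of $m=m(d)$, and hence uniformly in $m$. Since the box is a spanning subgraph of the torus, this gives the upper bound. The lower bound is in (\ref{dimer-old}).
\end{proof}

Each edge of the Hamming cube $Q_d$ lies in $d-1$ four-cycles, so we also have the following.

\begin{cor}
As $d\to\infty$, $\pmat(Q_d)=(d/e)^{2^{d-1}}\exp\{(1+o(1))2^{d-2}/d\}$.
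\end{cor}

\section{Proofs of Theorems \ref{thm-latin} and \ref{thm-graphs}}\label{sec-deduce}

We first record a crude form of Theorem \ref{thm-technical}. Take $j=\lceil n/d\rceil$, so that $1\le K\le2$. The number of perfect matchings of $B(D[R])$ is at most the product of the degrees on one side, and these degrees have mean at most $3$. So the bracketed term is at most $Cj$, and
\begin{equation}\label{crude}
H(M\mid G)\le n\log d+\log\frac{n!}{n^n}+\frac{Cn}{d}+\frac{2\omega n\log d}{d^2}.
\end{equation}
To replace $C$ here by about $1/2$ we take $K$ large and compare $D[R]$ with a random digraph.

\subsection{A random digraph}

For $\tau>0$ and a digraph $D$, let $Z_\tau(D)$ be the sum, over all matchings of $B(D)$, of $\tau$ raised to the number of uncovered vertices. Put $F_\tau(D)=\log Z_\tau(D)$. Then $\log\pmat(B(D))\le F_\tau(D)$. Also, adding an arc to $D$ increases $F_\tau(D)$ by an amount between $0$ and
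$$
\Lambda=\log(1+\tau^{-2}).
$$
This is because deleting the new edge from a matching that uses it multiplies the weight by $\tau^2$.

Let $D^*(j,K)$ be the digraph on $j$ vertices in which each of the $j(j-1)$ possible arcs is present independently with probability $K/j$.

\begin{lemma}\label{lem-random}
If $K\ge10$, $j\ge K^{10}$ and $\tau=K^{-3}$, then
$$
\E F_\tau(D^*(j,K))\le j\left(\log K-1+\frac1{2K}+\frac C{K^2}\right).
$$
\end{lemma}

\begin{proof}
Put $m=\lceil jK\rceil$ and $\mu=m/j$. Let $D'$ consist of $m$ arcs, each an independent uniform ordered pair of vertices. Loops and repeated arcs are allowed, and each contributes its own edge to $B(D')$. If instead we take a Poisson number $N$ of such arcs, with mean $-j^2\log(1-K/j)\le jK+K^2$, then discarding loops and repetitions leaves $D^*(j,K)$. Since $\E\max\{N-m,0\}\le3\sqrt{jK}$, we have
$$
\E F_\tau(D^*(j,K))\le\E F_\tau(D')+3\Lambda\sqrt{jK}\le \E F_\tau(D')+Cj/K^2.
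$$

Let $a_u$ and $b_u$ be the out-degree and in-degree of $u$ in $D'$. The vectors $a$ and $b$ are independent, and each entry is binomial with parameters $m$ and $1/j$. Given $a$ and $b$, heads are assigned to tails by a uniform permutation. So if $S$ and $S'$ are sets of $r$ vertices, the conditional expected number of sets of $r$ arcs with tail set $S$ and head set $S'$ is $\binom mr^{-1}\prod_{u\in S}a_u\prod_{u\in S'}b_u$. A matching of $B(D')$ consists of such a set of arcs together with some of the edges $uu'$, and therefore
$$
\E[Z_\tau(D')\mid a,b]=\sum_{r=0}^j\binom mr^{-1}[s^rt^r]\prod_u\bigl(1+(\tau+sa_u)(\tau+tb_u)\bigr).
$$
We bound the coefficient of $s^rt^r$ by evaluating the product at $s=t=\sqrt z$ and dividing by $z^r$, where $z=r/(m-r)\le1/(\mu-1)$. For this $z$ we have $\binom mrz^r\ge(1+z)^m/(m+1)$, since $r$ is a mode of the binomial distribution with parameters $m$ and $r/m$. We also have
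$$
1+(\tau+\sqrt z\,a_u)(\tau+\sqrt z\,b_u)\le\bigl(1+\tau^2+\tau(a_u+b_u)\bigr)(1+za_ub_u)
$$
and
$$
-m\log(1+z)\le-mz+\frac{m}{2(\mu-1)^2}\le -mz+\frac j{2\mu}+\frac{Cj}{K^2}.
$$
The quantities $j\tau^2+2\tau m$ and $\log((j+1)(m+1))$ are both at most $Cj/K^2$. Hence
\begin{equation}\label{first-moment}
\log\E[Z_\tau(D')\mid a,b]\le\sup_{z\ge0}\sum_u\bigl(\log(1+za_ub_u)-\mu z\bigr)+\frac j{2\mu}+\frac{Cj}{K^2}.
\end{equation}

Put $c_u=\max\{a_u,1\}\max\{b_u,1\}$. Using $\log y\le\mu y-1-\log\mu$ with $y=z+1/c_u$, we get, for every $z\ge0$,
\begin{equation}\label{tangent}
\log(1+za_ub_u)-\mu z\le\log c_u-\log\mu-1+\frac{\mu}{c_u}.
\end{equation}
It remains to take expectations. With $y=a_u/\mu-1$ we have
$$
\log\max\{a_u,1\}\le\log\mu+y-\frac{y^2}2+\frac{y^3}3
$$
(for $a_u=0$ this uses $\mu\ge10$). So $\E\log c_u\le2\log\mu-1/\mu+C/\mu^2$. Next,
$$
\E\frac1{\max\{a_u,1\}}\le\E\left[\frac1{a_u+1}+\frac3{(a_u+1)(a_u+2)}\right]\le\frac1\mu+\frac3{\mu^2},
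$$
and so by independence $\E[\mu/c_u]\le1/\mu+C/\mu^2$. The right-hand side of (\ref{tangent}) thus has mean at most $\log\mu-1+C/\mu^2$. The lemma follows from (\ref{first-moment}), Jensen's inequality and $K\le\mu\le K+1/j$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-latin}}

The lower bound is in (\ref{classical}). For the upper bound, assume that $n$ is large and let $(\pi_1,\ldots,\pi_n)$ be a uniform Latin square. Its rows are exchangeable, so the chain rule gives
$$
\log L(n)=\sum_{d=1}^nh_d,\qquad\mbox{where }h_d=H(\pi_1\mid\pi_{d+1},\ldots,\pi_n).
$$
Note that $h_1=0$. For $d\ge2$ put $x=\min\{d,n/d\}$. We will show that
\begin{equation}\label{row}
h_d\le n\log d+\log\frac{n!}{n^n}+\frac n{2d}+\frac{Cn}{d\,x^{1/60}}+\frac{2n\log d}{d^2}.
\end{equation}
The last two terms sum to $O(n)$, since $\sum_dd^{-61/60}<\infty$ and $\sum_{d\le n}(n/d)^{59/60}=O(n)$. By Stirling's formula the first three terms sum to $n^2\log n-2n^2+\frac32n\log n+O(n)$. So (\ref{row}) implies the theorem.

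Fix $d\ge2$, and put $G=\pi_1\cup\cdots\cup\pi_d$ and $M=\pi_1$. The rows $\pi_{d+1},\ldots,\pi_n$ determine $G$, so $h_d\le H(M\mid G)$. The arcs of $D=D(G,M)$ are the pairs $u\to\sigma_i(u)$, where $\sigma_i=\pi_1^{-1}\pi_i$ and $2\le i\le d$.

We claim that (\ref{omega}) holds with $\omega=1$. Condition on $\pi_1$ and on the unordered set of the other $n-1$ rows, so that $\{\pi_2,\ldots,\pi_d\}$ is a uniform $(d-1)$-subset of that set. A triple $(u,w,v)$ of distinct vertices is counted by $T(D)$ when the rows containing the edges $uM(w)$, $wM(v)$ and $uM(v)$ are all in this subset. None of these rows is $\pi_1$, and the third differs from the first two. Given $u$ and $w$, the first two coincide for at most one $v$. Hence
\begin{align*}
\frac{\E\,T(D)}{n(d-1)}&\le\frac1{n(d-1)}\left((n)_3\frac{(d-1)_3}{(n-1)_3}+(n)_2\frac{(d-1)_2}{(n-1)_2}\right)\\
&=\frac{(d-2)(d-3)}{n-3}+\frac{d-2}{n-2}\le\frac{(d-2)^2}{n-2}+1,
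\end{align*}
as claimed. If $x$ is below any fixed constant, (\ref{row}) now follows from (\ref{crude}). So from now on we assume that $x$ is large, and we set
$$
j=\lceil x^{1/30}n/d\rceil,\qquad K=dj/n.
$$
Then $x^{1/30}\le K\le x^{1/30}+1$ and $j\ge x\ge K^{10}$.

The next lemma is where the classical bounds are fed back into the argument. For $2\le i\le d$ let $X_{i,u,v}$ be the indicator of the event $\sigma_i(u)=v$. For $S\subseteq\cE$ let $X_S$ be the array of these variables with $u,v\in S$, and let $X_S^\circ$ be the part of it with $u\ne v$. On any such array, let $\nu$ denote the law of independent Bernoulli variables of mean $1/n$.

\begin{lemma}\label{lem-feedback}
If $R$ is a uniform $j$-subset of $\cE$, then $\E_R\,\KL(X_R^\circ\,\|\,\nu)\le CjKx^{-2/9}$.
\end{lemma}

\begin{proof}
For $1\le r\le n$ let $\delta(r)=r\log n!-H(\pi_1,\ldots,\pi_r)$. This is the relative entropy of $r$ rows with respect to $r$ independent uniform bijections. By (\ref{bregman}) we have $h_i\le n(\log i-1)+n(1+\log i)/i$, and by (\ref{lower}) we have $\sum_ih_i\ge\sum_in(\log i-1)$. Therefore
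$$
H(\pi_1,\ldots,\pi_r)=\sum_{i>n-r}h_i\ge\sum_{i>n-r}n(\log i-1)-Cn\log^2n.
$$
For $r\le n/2$ this gives $\delta(r)\le2r^2+Cn\log^2n$. Lemma \ref{lem-shearer} and exchangeability show that $\delta(r)/r$ is nondecreasing. Comparing with $r=\lceil n^{2/3}\rceil$ when $d$ is smaller than this, and using $x\le\sqrt n$, we obtain
\begin{equation}\label{deficit}
\delta(d)\le Cd\max\{d,n^{2/3}\}\le Cdn\,x^{-2/3}.
\end{equation}

Put $\ell=\lceil nx^{-2/9}\rceil$ and $s=\ell/n$, so that $j\le\ell\le n/4$. Let $S$ be a set of size $\ell$ and let $\sigma$ be a uniform permutation of $\cE$. Consider the probability that the pairs $(u,\sigma(u))$ lying in $S\times S$ form a prescribed set of size $r$. It is either zero or
$$
\frac{(n-\ell)_{\ell-r}}{(n)_\ell}\le\frac{(n-\ell)_\ell}{(n)_\ell}\,(n-2\ell)^{-r}\le\left(1-\frac1n\right)^{\ell^2}(n-2\ell)^{-r}.
$$
This is at most $(1-2s)^{-r}\le e^{4sr}$ times the probability of the same pattern under $\nu$.

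If $\pi_1,\ldots,\pi_d$ were independent and uniform, then $\sigma_2,\ldots,\sigma_d$ would be as well. By data processing, the relative entropy of $X_S$ with respect to its law in that model is at most $\delta(d)$. Combining this with the previous paragraph,
$$
\KL(X_S^\circ\,\|\,\nu)\le\KL(X_S\,\|\,\nu)\le\delta(d)+4s\,\E|E(D[S])|.
$$
When $S$ is uniform, $D[S]$ has on average at most $d\ell^2/n$ arcs.

Now choose $R$ as a uniform $j$-subset of a uniform $S$. Each coordinate of $X_S^\circ$ is a coordinate of $X_R^\circ$ with probability at most $(j/\ell)^2$. So Lemma \ref{lem-shearer} and (\ref{deficit}) give
$$
\E_R\,\KL(X_R^\circ\,\|\,\nu)\le\frac{j^2}{\ell^2}\left(\delta(d)+\frac{4sd\ell^2}n\right)=jK\left(\frac{\delta(d)}{dns^2}+4s\right)\le CjKx^{-2/9}.\qedhere
$$
\end{proof}

Put $\tau=K^{-3}$ and fix $R$. Regard $F=F_\tau(D[R])$ as a function of the array $X_R^\circ$, an arc $u\to v$ being present if $X_{i,u,v}=1$ for some $i$. Under $\nu$ the arcs are independent and each has probability at most $d/n=K/j$. By monotonicity, $\E_\nu F\le\E F_\tau(D^*(j,K))$.

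Expose the at most $dj^2$ coordinates one at a time under $\nu$. Each increment of the Doob martingale of $F$ has the form $c(X-1/n)$, where $X$ is the new coordinate and $c\in[0,\Lambda]$ is determined by the earlier ones. For $0\le y\le1$ we have
$$
\E_\nu e^{y(X-1/n)}\le e^{(e^y-1-y)/n}\le e^{y^2/n}.
$$
It follows that $\log\E_\nu e^{\theta(F-\E_\nu F)}\le\theta^2\Lambda^2jK$ for $0<\theta\le1/\Lambda$.

We apply (\ref{variational}) to $\theta F$ with $\theta=x^{-1/9}/\Lambda$, and average over $R$ using Lemma \ref{lem-feedback}. This gives
$$
\E F_\tau(D[R])\le\E F_\tau(D^*(j,K))+C\Lambda jKx^{-1/9}.
$$
The last term is at most $CjK^{-7/3}\log K\le Cj/K^2$. By Lemma \ref{lem-random}, and since $j/K=n/d$, the bracketed term in Theorem \ref{thm-technical} is at most $n/(2d)+Cn/(dK)$. This proves (\ref{row}), and with it Theorem \ref{thm-latin}.

\subsection{The proof of Theorem \ref{thm-graphs}}

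The lower bound is (\ref{lower}). For the upper bound let $M$ be a uniform perfect matching of $G$, so that $H(M)=\log\pmat(G)$, and put $D=D(G,M)$. We again begin by extracting local information from the classical bounds. Set $\xi=\zeta+(\log d)/d$, and note that $\xi\log d\to0$.

\begin{lemma}\label{lem-typical}
For large $d$ we have $\E\sum_{e\in M}c(e)\le C\xi nd^2$. Moreover, the expected number of pairs $(u,v)$ with $u\to v\to u$ in $D$ is at most $Cnd/\log(1/\xi)$.
\end{lemma}

\begin{proof}
Expose the values $M(u)$ in a uniformly random order of $\cE$. Call a neighbor of $u$ {\em available} if it has not been matched before $u$ is reached. Given $M$, the number $a$ of available neighbors of $u$ is uniform on $\{1,\ldots,d\}$. Given also $a$, the available neighbors are $M(u)$ and a uniform $(a-1)$-subset of the other $d-1$ neighbors.

We apply (\ref{predict}) at each step with $f(e)=c(e)/d^2\in[0,1]$. Since $e^f\le1+2f$,
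$$
\log\sum_{y\ {\rm available}}e^{f(uy)}\le\log a+\frac2a\sum_{y\ {\rm available}}f(uy).
$$
The right-hand side has mean at most
$$
\frac{\log d!}d+\frac{2(1+\log d)}d+\frac2{d-1}\sum_{y\sim u}f(uy).
$$
Summing over $u$, and using $\sum_ef(e)=\zeta nd$, we get
$$
H(M)\le n(\log d-1)+\frac{3n(1+\log d)}d+4\zeta n-\E\sum_{e\in M}f(e).
$$
Since $H(M)\ge n(\log d-1)$, the first statement follows.

For an edge $e=uy$ of $G$, let $t(e)$ be the number of edges of $M$ that are opposite to $e$ on some four-cycle. Let $t^-(e)$ count those among them that are exposed before $u$ is reached. Then $t(e)\le d$ and $\sum_{e\in E(G)}t(e)=\sum_{e\in M}c(e)$. The number of pairs in the second statement is $\sum_{e\in M}t(e)$.

Apply (\ref{predict}) with $f=\theta t^-/d$, where $\theta=\log(1/\xi)$, now allowing all $d$ neighbors of $u$. By convexity $e^f\le1+e^\theta t/d$. Also, for $e\in M$, the mean of $t^-(e)$ given $M$ is $t(e)/2$. So
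$$
n(\log d-1)\le H(M)\le n\log d+\frac{e^\theta}{d^2}\,\E\sum_{e\in M}c(e)-\frac\theta{2d}\,\E\sum_{e\in M}t(e).
$$
The middle term on the right is at most $Cn$ by the first statement, and the second statement follows.
\end{proof}

Let $Y$ be the adjacency matrix of $D$, so that $A=I+Y$ is a biadjacency matrix of $G$. Counting closed walks of length four, and noting that $d$ is a singular value of $A$, we have
\begin{equation}\label{four}
d^4\le{\rm tr}\bigl((AA^{\top})^2\bigr)=\zeta nd^3+nd(2d-1).
\end{equation}
Thus $d/n\le\zeta+2/d$, so $\log d=o(n/d)$ and hence also $\log n=o(n/d)$.

Fix $K_0\ge10$, and put $\tau=K_0^{-3}$ and $j=\lceil K_0n/d\rceil$. Then $j\to\infty$ and $K=dj/n\to K_0$. Let $R$ be a uniform $j$-subset of $\cE$, independent of $M$.

\begin{lemma}\label{lem-local}
We have $\E F_\tau(D[R])=\E F_\tau(D^*(j,K_0))+o(j)$.
\end{lemma}

\begin{proof}
Let $J$ be a fixed, weakly connected, loopless digraph on $p$ vertices. Write $N_J(\cdot)$ for the number of injective homomorphisms from $J$. We first show that
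\begin{equation}\label{counts}
\frac{\E N_J(D[R])}j\longrightarrow
\begin{cases}
K_0^{p-1}&\mbox{if $J$ is an oriented tree,}\\
0&\mbox{otherwise.}
\end{cases}
\end{equation}
We have $\E N_J(D[R])=(1+o(1))(j/n)^p\,\E N_J(D)$. If $J$ is an oriented tree then $n(d-p)^{p-1}\le N_J(D)\le nd^{p-1}$, which gives the first case.

Otherwise $J$ contains a cycle, with some orientation, of some length $\ell\ge2$. An embedding of this cycle extends to $J$ in at most $d^{p-\ell}$ ways. So it suffices to show that the cycle has $o(nd^{\ell-1})$ embeddings in expectation. For $\ell=2$ this follows from Lemma \ref{lem-typical}. For $\ell\ge3$ the number of embeddings is at most $\sum_i|\rho_i|^\ell$, where the $\rho_i$ are the eigenvalues of $Y+Y^{\top}$. We have $|\rho_i|\le2d$ and $\sum\rho_i^2\le4nd$. The triangle inequality for the Schatten $4$-norm, applied to $Y+Y^{\top}=A+A^{\top}-2I$, together with (\ref{four}), gives $\sum\rho_i^4=o(nd^3)$. By Cauchy--Schwarz,
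$$
\sum_i|\rho_i|^\ell\le(2d)^{\ell-3}\Bigl(\sum_i\rho_i^2\Bigr)^{1/2}\Bigl(\sum_i\rho_i^4\Bigr)^{1/2}=o(nd^{\ell-1}).
$$
This proves (\ref{counts}). The same limits clearly hold for $D^*(j,K_0)$.

Now let $D'$ be any digraph on $j$ vertices, and let $m_r$ be the number of matchings of size $r$ in $B(D')$. The Heilmann--Lieb theorem \cite{HeilmannLieb} says that the roots $\theta_1,\ldots,\theta_{2j}$ of $\sum_r(-1)^rm_rz^{2j-2r}$ are real. Evaluating this polynomial at $z=\tau\sqrt{-1}$ gives
\begin{equation}\label{roots}
F_\tau(D')=\frac12\sum_{i=1}^{2j}\log(\tau^2+\theta_i^2).
\end{equation}
By a theorem of Godsil \cite{Godsil}, $\sum_i\theta_i^r$ is the number of closed {\em tree-like} walks of length $r$ in $B(D')$. These are the walks that lift to closed walks in the tree of self-avoiding paths from their starting point. Whether a walk is tree-like depends only on the walk itself. Each walk projects to a weakly connected subdigraph of $D'$ with at most $r$ arcs. So $\sum_i\theta_i^r$ is a fixed finite linear combination of the counts $N_J(D')$.

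By (\ref{counts}), the expected empirical distributions of the roots for $D[R]$ and for $D^*(j,K_0)$ therefore have the same limiting moments $M_r$. In any graph the number of walks of length $r$ is at most the sum of the $r$th powers of the degrees (apply H\"older's inequality to the stationary random walk). Applying this to $B(D^*(j,K_0))$ shows that $0\le M_r\le\E(1+P)^r$, where $P$ is Poisson with mean $K_0$. So $\sum_rM_r/r!<\infty$, and the $M_r$ determine a unique distribution. Both sequences of distributions converge weakly to it, with bounded second moments. The lemma now follows from (\ref{roots}).
\end{proof}

By Lemmas \ref{lem-random} and \ref{lem-local}, the bracketed term in Theorem \ref{thm-technical} is at most $(n/d)(1/2+C/K_0+o(1))$. Each triple $(u,w,v)$ counted by $T(D)$ gives a different four-cycle through the edge $wM(w)$, so $T(D)\le\sum_{e\in M}c(e)$. By Lemma \ref{lem-typical} we may therefore take $\omega=C\xi d$, and then $\omega n(\log d)/d^2=o(n/d)$. Finally, $\log(n!/n^n)=-n+o(n/d)$. Theorem \ref{thm-technical} gives
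$$
\log\pmat(G)\le n(\log d-1)+\frac nd\left(\frac12+\frac C{\sqrt{K_0}}+o(1)\right).
$$
Since $K_0$ may be taken arbitrarily large, Theorem \ref{thm-graphs} follows.

\section{Proof of Theorem \ref{thm-technical}}\label{sec-tech}

We follow Radhakrishnan's proof of (\ref{bregman}), but we do not treat the available neighbors of a vertex as equally likely. A neighbor that has few other options is more likely to be the partner, and allowing for this saves the logarithm.

\subsection{Entropy}\label{sec-entropy}

Random variables here take finitely many values. The entropy of $X$ is $H(X)=-\sum_x\Pr(X=x)\log\Pr(X=x)$, and $H(X\mid Y)=H(X,Y)-H(Y)$. We use the chain rule, and the fact that conditioning on less information cannot decrease entropy; see \cite{CoverThomas}.

Suppose that $X$ always lies in a set $S(Y)$ determined by $Y$. Then for any real function $f$,
\begin{equation}\label{predict}
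H(X\mid Y)\le-\E f(X,Y)+\E\log\sum_{x\in S(Y)}e^{f(x,Y)}.
\end{equation}
This is Gibbs' inequality, applied to the prediction proportional to $e^f$. With $f=0$ it says that $H(X\mid Y)\le\E\log|S(Y)|$.

The relative entropy of $X$ with respect to a probability measure $\nu$ is
$$
\KL(X\,\|\,\nu)=\sum_x\Pr(X=x)\log\frac{\Pr(X=x)}{\nu(x)}.
$$
It does not increase when the same map is applied to $X$ and to $\nu$ (data processing). For any real function $f$ it satisfies
\begin{equation}\label{variational}
\E f(X)\le\KL(X\,\|\,\nu)+\log\E_\nu e^f.
\end{equation}
We use Shearer's lemma \cite{CGFS} in the following well-known form.

\begin{lemma}\label{lem-shearer}
Let $X=(X_1,\ldots,X_m)$ and let $\nu$ be a product measure. Let $A$ be a random subset of $\{1,\ldots,m\}$ that contains each index with probability at most $p$. Writing $X_A$ and $\nu_A$ for the restrictions to $A$, we have
$$
\E_A\,\KL(X_A\,\|\,\nu_A)\le p\,\KL(X\,\|\,\nu).
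$$
\end{lemma}

\begin{proof}
Let $k_i\ge0$ be the mean relative entropy, with respect to $\nu_i$, of the law of $X_i$ given $X_1,\ldots,X_{i-1}$. The chain rule gives $\KL(X\,\|\,\nu)=\sum_ik_i$. The chain rule and convexity give $\KL(X_A\,\|\,\nu_A)\le\sum_{i\in A}k_i$ for each fixed $A$. Now average over $A$.
\end{proof}

\subsection{Notation and definitions}

Choose a uniformly random order of $\cE$, independent of $(G,M)$, and expose the values of $M$ in this order. Let $R_i$ be the set of the last $i$ vertices, and let $G_i$ be the subgraph of $G$ induced by $R_i\cup M(R_i)$. The graph $G_i$ is determined by $G$, the order, and the values of $M$ outside $R_i$. Let $g_i$ be the conditional entropy, given this information, of the partner of the first vertex of $R_i$. By the chain rule,
\begin{equation}\label{chain}
H(M\mid G)\le\sum_{i=j+1}^ng_i+\E\log\pmat(G_j).
\end{equation}
The last term equals $\E\log\pmat(B(D[R]))$.

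Fix $i>j$, and let $u$ be the first vertex of $R_i$. Given $(G,M)$, the set $R_i$ is a uniform $i$-subset of $\cE$, and $u$ is uniform in $R_i$. Set
$$
k=\frac{di}n,\qquad p=\frac{d-1}{n-1},\qquad\kappa=1+(i-1)p,\qquad\varepsilon=\left(1-\frac in\right)(1-p).
$$
Then $k>1$, $0\le\varepsilon\le1$, and a direct calculation gives $\kappa=k+\varepsilon$.

For $v\in R_i$ let $a_v$ and $b_v$ be the degrees in $G_i$ of $v$ and of $M(v)$ respectively, and put
$$
\alpha_v=\frac{a_v}\kappa-1,\qquad\beta_v=\frac{b_v}\kappa-1.
$$
We write $\sum'_v$ for the sum over those $v\in R_i$ for which $M(v)$ is adjacent to $u$. Its terms are $v=u$ and the out-neighbors of $u$ in $D[R_i]$.

\subsection{Degree statistics}

Given $(G,M)$ and $u$, each of $a_u-1$ and $b_u-1$ is hypergeometric. It counts the marked elements in a sample of size $i-1$ from a set of size $n-1$ in which $d-1$ elements are marked. In particular $\alpha_u$ and $\beta_u$ have the same law, with mean $0$. Their common variance $\sigma^2$ satisfies
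\begin{equation}\label{variance}
\sigma^2=\frac{(i-1)p(1-p)(n-i)}{(n-2)\kappa^2}\ge\frac{(\kappa-1)\varepsilon}{\kappa^2}\ge\frac\varepsilon\kappa-\frac1{\kappa^2}.
\end{equation}
By Hoeffding \cite[Theorem 4]{Hoeffding}, the mean of a convex function of a hypergeometric variable is at most that for the corresponding binomial. This gives
\begin{equation}\label{moments}
\sigma^2\le\kappa^{-1},\qquad\E\alpha_u^4\le3\kappa^{-2},\qquad\E|\alpha_u|^3\le3\kappa^{-3/2}.
\end{equation}
Counting the edges of $G_i$ from each side shows that, for any function $\phi$,
\begin{equation}\label{double}
\E{\sum_v}'\phi(\alpha_u)=\E{\sum_v}'\phi(\beta_v)=\kappa\,\E[(1+\alpha_u)\phi(\alpha_u)].
\end{equation}
The one further quantity we need is the correlation between the degrees at the two ends of an edge. This is the only place where (\ref{omega}) is used.

\begin{lemma}\label{lem-correlation}
Let $\chi=\kappa^{-1}\,\E\sum'_v\alpha_u\beta_v$. Then $\chi\le2\kappa^{-2}+2\omega n/(d^2i)$.
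\end{lemma}

\begin{proof}
The term $v=u$ contributes at most $\sigma^2/\kappa\le\kappa^{-2}$. The other terms contribute $(\kappa-1)/\kappa$ times the average, over $(G,M)$ and over the $n(d-1)$ arcs $u\to v$ of $D$, of the mean of $\alpha_u\beta_v$ conditioned on $u,v\in R_i$.

Fix such an arc. The rest of $R_i$ is a uniform $(i-2)$-subset of $\cE\setminus\{u,v\}$. The variables $a_u-2$ and $b_v-2$ count its elements in two sets of size $d-2$, namely the other out-neighbors of $u$ and the other in-neighbors of $v$. Both $a_u$ and $b_v$ therefore have conditional mean $2+(d-2)(i-2)/(n-2)$, which lies in $[\kappa,\kappa+1]$. So the product of the conditional means of $\alpha_u$ and $\beta_v$ is at most $\kappa^{-2}$.

Let $q(u,v)$ be the size of the intersection of the two sets, and put $\varphi=(i-2)/(n-2)\le i/n$. The indicator that a given element is sampled has variance $\varphi(1-\varphi)$, and two different indicators have covariance $-\varphi(1-\varphi)/(n-3)$. So the conditional covariance of $a_u$ and $b_v$ is
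$$
\varphi(1-\varphi)\,\frac{n-2}{n-3}\left(q(u,v)-\frac{(d-2)^2}{n-2}\right).
$$
The sum of $q(u,v)$ over all arcs is $T(D)$. By (\ref{omega}), the average covariance is at most $2\omega i/n$. Dividing by $\kappa^2\ge(di/n)^2$ completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{thm-technical}}

We apply (\ref{predict}) to $M(u)$, giving each neighbor $y$ of $u$ in $G_i$ the score
$$
f(y)=-\left(\frac{\deg_{G_i}(u)}\kappa-1\right)-\left(\frac{\deg_{G_i}(y)}\kappa-1\right).
$$
This depends only on information that has already been exposed, and $f(M(v))=-\alpha_u-\beta_v$. In particular $\E f(M(u))=0$. So (\ref{predict}) and Jensen's inequality give
\begin{equation}\label{step}
g_i\le\log\E{\sum_v}'e^{-\alpha_u-\beta_v}.
\end{equation}
Since $\alpha_u+\beta_v\ge-2$, Taylor's theorem gives
$$
e^{-\alpha_u-\beta_v}\le1-\alpha_u-\beta_v+\frac{\alpha_u^2+\beta_v^2}2+\alpha_u\beta_v+C\bigl(|\alpha_u|^3+|\beta_v|^3\bigr).
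$$
We sum over $v$ and take expectations using (\ref{double}). The constant term gives $\kappa$, the two linear terms give $-2\kappa\sigma^2$, and the two squares give $\kappa(\sigma^2+\E\alpha_u^3)$. The mixed term gives $\kappa\chi$. By (\ref{moments}), $\E\alpha_u^3$ and the cubic terms together contribute at most $C\kappa^{-1/2}$. Hence
$$
\E{\sum_v}'e^{-\alpha_u-\beta_v}\le\kappa\bigl(1-\sigma^2+\chi+C\kappa^{-3/2}\bigr),
$$
and so by (\ref{step}),
$$
g_i\le\log\kappa-\sigma^2+\chi+C\kappa^{-3/2}.
$$
Now
$$
\log\kappa\le\log k+\frac\varepsilon k\le\log k+\frac\varepsilon\kappa+\frac1{k^2}.
$$
The term $\varepsilon/\kappa$ is cancelled by the lower bound (\ref{variance}) on $\sigma^2$. With Lemma \ref{lem-correlation} we arrive at
\begin{equation}\label{key}
g_i\le\log\frac{di}n+C\left(\frac n{di}\right)^{3/2}+\frac{2\omega n}{d^2i}.
\end{equation}

It remains to sum (\ref{key}) over $j<i\le n$. The second terms sum to at most $C(n/d)^{3/2}j^{-1/2}=Cn/(d\sqrt K)$. The third terms sum to at most $2\omega n(\log d)/d^2$, since $n/j\le d$. For the first terms, $j!\ge(j/e)^j$ gives
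$$
\sum_{i=j+1}^n\log\frac{di}n\le n\log d+\log\frac{n!}{n^n}-j(\log K-1).
$$
Substituting these three bounds into (\ref{chain}) proves Theorem \ref{thm-technical}.

\section{Discussion and open problems}\label{sec-open}

\subsection{The linear term for Latin squares}

Summing (\ref{gurvits}) without simplifying it shows that the linear term in Theorem \ref{thm-latin} is at least $(\frac32\log(2\pi)-1+o(1))n$. The bound (\ref{gurvits}) contains a factor of about $\sqrt{2\pi d}$, and for a random-like graph one expects $\sqrt{2\pi n}$ in its place. Making this change in every row leads, heuristically, to the following.

\begin{conj}
We have $\log L(n)=n^2\log n-2n^2+\frac32n\log(2\pi n)-\frac n2+o(n)$.
\end{conj}

Our argument loses a linear amount in the rows for which $d$ or $n/d$ is bounded. For the upper bound in the conjecture, these are the only rows that need a new estimate.

\subsection{Further terms for the dimer constant}

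Lemma \ref{lem-local} is proved by the method of moments and gives no useful rate. We expect that the error in Theorem \ref{thm-graphs} is governed by the four-cycles.

\begin{conj}
For every $d$-regular bipartite $G$ with $d\ge2$,
$$
\log\pmat(G)\le n\left(\log d-1+\frac1{2d}\right)+\frac{Cn\log d}d\left(\zeta+\frac1d\right).
$$
\end{conj}

This would determine $\lambda_d$ to within $O(d^{-2}\log d)$. Federbush's coefficient $5/96$, and the later terms of his expansion, are not reached by our results.

\end{document}
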